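# THE PHASE DIAGRAM OF INTERACTING DIFFUSIONS WITH QUADRATIC NOISE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the system

$$dX_i(t)=\sum_{j\in\mathbb Z^d}a(i,j)[X_j(t)-X_i(t)]\,dt+\sqrt b\,X_i(t)\,dW_i(t),\qquad i\in\mathbb Z^d,$$

where $a(\cdot,\cdot)$ is a random walk kernel with irreducible and transient symmetrization. Let $b_*$ be the threshold for survival and $b_p$, $p>1$, the threshold for a bounded $p$th moment. Greven and den Hollander conjectured that $b_*>b_2>b_3>\cdots$ and that the system dies out at $b_*$. We show that:

(A) If $d\ge3$, then $b_*>b_2>b_3>\cdots$ for every kernel.

(B) If $d\in\{1,2\}$, then for every $m$ there is a transient fractional Laplacian with $b_*=b_2=\cdots=b_m$.

(C) For every kernel, $p\mapsto b_p$ is continuous and strictly decreasing, apart from a possible initial plateau at height $b_*$. Its inverse is the tail exponent of the equilibrium.

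(D) In case (B) the system dies out at $b_*$. In case (A), if the jumps have a finite moment of some positive order, it survives at $b_*$, and $b_*$ strictly exceeds the threshold $b_{**}$ of the quenched collision local time.

## 1. Introduction and main results

### 1.1. Motivation and background

Greven and den Hollander [10], building on Carmona and Molchanov [7], showed that the system above has nontrivial equilibria for $b<b_*$ and dies out for $b>b_*$. For symmetric kernels they characterized the thresholds $b_2\ge b_3\ge\cdots$ of the integer moments. They conjectured that $b_*>b_2$ for every transient kernel (their Conjecture 1.8), and they asked four further questions:

- Is $b_2>b_3>\cdots$?
- Does the system die out at $b_*$?
- Is extinction exponentially fast for all $b>b_*$?
- Does $b_*$ equal the lower bound $b_{**}$ that comes from Birkner's criterion [3]?

Conjecture 1.8 has so far been approached by proving $b_{**}>b_2$. This was done under regularity assumptions for strongly transient walks [4], for walks with finite variance in $d\ge3$ [2, 5, 6], and for stable walks on $\mathbb Z$ of index at most $2/3$ [1]. A further extension was announced in [21]. Theorem 1.4 below shows that the inequality does not extend to all transient kernels.

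The closest work concerns directed polymers in discrete time. Junk and Lacoin [14, 15, 16] proved that the limiting partition function has a power tail. For walks with polynomial tails they proved exponential decay above the critical point, and survival at the critical point *provided* it exceeds the $L^2$-threshold. In terms of the tail exponent $\alpha$ of the first meeting time of two walks, they verified this proviso for $\alpha>1/2$, found counterexamples with $\alpha=0$, and conjectured it for all $\alpha>0$. They left open whether survival always holds at the $L^2$-threshold. For simple random walk, Junk [13] proved continuity of the tail exponent between the two thresholds, and strict monotonicity there for finitely supported disorder (see also [17]). Hong, Xiong and Xu [12] proved critical survival and sharpness for a model in continuous space.

We decide Conjecture 1.8 in every dimension. We also answer the four questions, the last two under the moment condition (1.3). In particular, the continuous-time version of the conjecture in [16] is false, and survival can fail at the $L^2$-threshold. The power tail in Theorem 1.1(c), survival at $b_*$ when $b_*>b_2$ and (1.3) holds, and Theorem 1.6 are counterparts of results of Junk and Lacoin.

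### 1.2. Open problems

Two matters are not settled here.

(A) In $d=1,2$ we have no explicit criterion for the type of a kernel, in the sense of Theorem 1.2. The kernels (1.4) are of type I for $\alpha\ge1/2$ and of type II for small $\alpha$. We do not locate the change.

(B) Theorems 1.5 and 1.6 exclude some extremely heavy-tailed walks. In discrete time the analogue of Theorem 1.6 fails for such walks [20].

### 1.3. Outline

The model is defined in Section 1.4 and the results are stated in Sections 1.5–1.6. Section 2 introduces an exponent $\kappa(b)$ and shows that it governs all moments, except possibly at $b=b_2$. Section 3 derives the shape of $p\mapsto b_p$. Section 4 decides what happens at $b_2$. Section 5 deals with $b_{**}$ and the speed of extinction.

### 1.4. The model

Throughout, $a(i,j)=a(0,j-i)$, $a(0,0)=0$, and $\widehat a(i,j)=\frac12[a(i,j)+a(j,i)]$ is irreducible and transient. The $W_i$ are independent standard Brownian motions and $X_i(0)=\Theta>0$ for all $i$.

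By [10, Proposition 2.5 and the proof of Lemma 4.3], $X(t)$ converges in law to an equilibrium $\nu_\Theta$ whose mean is either $\Theta$ or $0$. Accordingly we say that the system *survives* or *dies out*. For real $p>1$ put

$$b_*=\sup\{b:\text{the system survives}\},\qquad b_p=\sup\{b:\sup_tE[X_0(t)^p]<\infty\},$$

$$\chi_p(b)=\lim_{t\to\infty}t^{-1}\log E[X_0(t)^p].$$

Let $\xi,\xi'$ be independent rate-1 walks with kernel $a$, started at $0$. Write

$$L_t=\int_0^t1_{\{\xi_s=\xi'_s\}}ds,\qquad a_t(x)=P(\xi_t=x),\qquad g(t)=\|a_t\|_2^2,$$

where $\|\cdot\|_p$ is the norm of $\ell^p(\mathbb Z^d)$. By [10, (1.20) and Lemma 4.6],

$$b_2=\Big(\int_0^\infty g\Big)^{-1}\le b_{**}:=\sup\{b:E^{\xi'}e^{bL_\infty}<\infty\ \ \xi\text{-a.s.}\}\le b_*.\tag{1.1}$$

Define

$$p_c=\inf\Big\{p>1:\int_0^\infty\|a_t\|_p^p\,dt<\infty\Big\}\in[1,2].\tag{1.2}$$

Jensen's inequality gives $\|a_t\|_p^p\le g(t)^{p-1}$ for $p\le2$. Irreducibility gives the standard bound $g(t)\le Ct^{-d/2}$. Hence $p_c\le1+2/d$, with equality for finite variance by Chebyshev's inequality. We check in Section 5.2 that $p_c>1$ whenever

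$$\sum_x|x|^\zeta a(0,x)<\infty\quad\text{for some }\zeta>0.\tag{1.3}$$

### 1.5. Phase transitions

The first two theorems hold for every kernel.

**Theorem 1.1.**

(a) *The map $p\mapsto b_p$ is positive, continuous and nonincreasing, and $p\mapsto(p-1)b_p$ is nondecreasing and at most $2$. Moreover, $\chi_p(b)>0$ if and only if $b>b_p$.*

(b) *There is a $\bar p\in[p_c,\infty)$ such that $b_p=b_*$ for $1<p\le\bar p$. On $(\bar p,\infty)$, $b_p$ decreases strictly from $b_*$ to $0$.*

(c) *If the system survives at $b$, then $\nu_\Theta(X_0>A)\asymp A^{-\kappa}$ as $A\to\infty$, where $\kappa=\max\{p>1:b_p\ge b\}$.*

**Theorem 1.2.** *Call the kernel of type I if the system survives at $b_2$, and of type II otherwise.*

(I) *For type I, $\bar p=p_c$. Hence $b_2>b_3>\cdots$, and $b_*>b_2$ if and only if $p_c<2$. If $p_c>1$, then $b_*<\infty$ and the system survives at $b_*$, with tail exponent $p_c$. If $p_c=1$ and $b_*<\infty$, then it dies out at $b_*$.*

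(II) *For type II, $b_*=b_2$. If moreover $p_c<2$, then $\bar p>2$.*

Thus, when $p_c<2$, we have $b_*>b_2$ if and only if $b_p<b_2$ for all $p>2$.

**Theorem 1.3.** *If $g(t)=O(t^{-3/2})$, then the kernel is of type I and $b_*>b_2>b_3>\cdots$. In particular, this holds for every kernel in $d\ge3$.*

For $d\in\{1,2\}$ and $\alpha>0$, consider the fractional Laplacian with symbol

$$\lambda(k)=\Big(1-\frac1d\sum_{j=1}^d\cos k_j\Big)^{d/(2+2\alpha)}.\tag{1.4}$$

For $0<s<1$ the Taylor coefficients of $1-(1-z)^s$ are nonnegative and sum to 1. Hence there is a symmetric irreducible kernel for which $\sum_xa(0,x)(1-\cos k\cdot x)$ is a constant multiple of $\lambda(k)$. It has $g(t)\asymp t^{-1-\alpha}$, so it is transient and $p_c<2$.

**Theorem 1.4.** *There is a $c_0>0$ such that, for $d\in\{1,2\}$, $m\ge3$ and $0<\alpha\le c_0/m^2$, the kernel (1.4) is of type II and $b_*=b_2=b_3=\cdots=b_m$.*

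So Conjecture 1.8 of [10] holds for all transient kernels on $\mathbb Z^d$ if and only if $d\ge3$.

### 1.6. Finer analysis near $b_*$

**Theorem 1.5.** *Suppose that $p_c>1$. Then $b_{**}<b_*$ if and only if $b_2<b_*$.*

Birkner's criterion is therefore never sharp in $d\ge3$ under (1.3). This includes simple random walk.

**Theorem 1.6.** *Under (1.3), for every $b>b_*$ there are $\theta\in(0,1)$ and $c,C>0$ such that $E[X_0(t)^\theta]\le Ce^{-ct}$ for all $t$.*

In particular, the quenched Lyapunov exponent $\lim t^{-1}\log X_0(t)$ is negative for $b>b_*$ whenever it exists.

## 2. Moment calculations

Sections 2.1–2.2 contain elementary facts about moments. Section 2.3 provides two lemmas that are used repeatedly. Section 2.4 determines the tail of the total mass.

### 2.1. Representation formula

Put

$$\mathcal W_{s,t}(\xi)=\exp\Big(\sqrt b\int_s^tdW_{\xi_z}(z)-\frac b2(t-s)\Big),\qquad U_{s,t}(x,y)=E^\xi[\mathcal W_{s,t}(\xi);\,\xi_t=y\mid\xi_s=x].$$

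For $u\in\ell^1_+$ let $u_t(y)=\sum_xu(x)U_{0,t}(x,y)$. This is a strong Markov process with continuous paths in $\ell^1$, adapted to the filtration $(\mathcal F_t)$ of $W$. It satisfies

$$u_t(x)=(u_s*a_{t-s})(x)+\sqrt b\int_s^t\sum_yu_z(y)a_{t-z}(x-y)\,dW_y(z).\tag{2.1}$$

Its mass $\|u_t\|_1$ is a martingale with finite moments of all orders and with bracket $b\int_0^t\|u_s\|_2^2ds$.

For $u=\delta_0$ we write $v_t$ instead of $u_t$, and we put

$$Z_t=\|v_t\|_1,\qquad M_p(t)=EZ_t^p,\qquad N_p(t)=E\|v_t\|_p^p,\qquad\tau_A=\inf\{t:Z_t\ge A\}.$$

The Feynman–Kac formula [10, Lemma 2.1], with the noise reversed in time, shows that $X_0(t)$ has the law of $\Theta Z_t$. Hence $X_0$ under $\nu_\Theta$ has the law of $\Theta Z_\infty$, and survival means that $Z$ is uniformly integrable.

**Lemma 2.1.** *Let $p>1$.*

(a) *For $u\in\ell^1_+$ we have $E\|u_t\|_p^p=E\|u*v_t\|_p^p$, and*

$$N_p(t)\|u\|_p^p\le E\|u_t\|_p^p\le M_p(t)\|u\|_p^p,\qquad E\|u_t\|_1^p\le M_p(t)\|u\|_1^p.$$

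*In particular, $N_p$ is supermultiplicative and $M_p$ is submultiplicative.*

(b) *$M_p(t)$ and $N_p(t)$ are nondecreasing in $b$. Survival at $b'$ implies survival at all $b<b'$.*

(c) *$\chi_p(b)$ is continuous in $b$ and in $p$.*

(d) *$(p-1)b_p$ is nondecreasing in $p$ and at most $2$.*

*Proof.* (a) Reversing time and reflecting space shows that $(U_{0,t}(x-y,x))_y$ has the law of $v_t$ for each $x$. This gives the identity. The bounds follow from $(\sum c_i)^p\ge\sum c_i^p$ and the inequalities of Young and Minkowski.

(b) Drive the system with parameter $b'$ by $\sqrt{b/b'}\,W+\sqrt{1-b/b'}\,W'$, with $W'$ an independent copy of $W$. Then $v_t^b=E[v_t^{b'}\mid W]$. Apply Jensen's inequality.

(c) We have $0\le\chi_p(b)\le bp(p-1)/2$. By Hölder's inequality, $\chi_p(b)+pb/2$ is convex in $p$ and convex in $\sqrt b$.

(d) By the identity in (b), $Z_t^b$ is the image of $Z_t^{b'}$ under the Ornstein–Uhlenbeck operator with correlation $\sqrt{b/b'}$. Nelson's hypercontractivity theorem [19] gives $\|Z_t^b\|_{L^q}\le\|Z_t^{b'}\|_{L^p}$ for $q>p$ and $(q-1)b=(p-1)b'$. (This use of it follows [18].) Monotonicity follows. Keeping only the path without jumps gives $N_p(t)\ge e^{-pt+bp(p-1)t/2}$, whence the upper bound. □

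### 2.2. The exponent $\kappa$ and the second moment

Define

$$\kappa=\kappa(b)=\inf\{p>1:\sup_tN_p(t)>1\}\in[1,\infty).$$

This is nonincreasing in $b$. Since $N_p(t)$ is convex in $p$ and $N_1=1$, Fatou's lemma and supermultiplicativity give

$$N_p\le1\ \text{ for }1\le p\le\kappa,\qquad N_p(S)\ge2\text{ for some }S\ \text{ if }p>\kappa.\tag{2.2}$$

In the second case $\chi_p(b)>0$, because $M_p\ge N_p$.

Let $r(t)=N_2(t)=E[e^{bL_t};\xi_t=\xi'_t]$, and write $\star$ for convolution in time. By (2.1),

$$r=g+b\,g\star r,\qquad M_2(t)=1+b\int_0^tr.$$

Taking Laplace transforms shows, for $f,k\ge0$, that

$$f=k+b\,k\star f\ \text{ and }f\text{ bounded}\quad\Longrightarrow\quad b\int_0^\infty k\le1.\tag{2.3}$$

Hence $\kappa(b)<2$ for $b>b_2$.

Let $\eta=\xi-\xi'$, let $\mathcal L$ be its generator, and let $h(x)$ be the probability that $\eta$ hits $0$ from $x$. Since $h$ is the Green function of $\eta$ divided by its value $1/b_2$ at $0$, we have $\mathcal Lh=-b_2\delta_0$. By Itô's formula, $\sum_{x,y}v_t(x)v_t(y)h(x-y)$ has drift $(b-b_2)\|v_t\|_2^2$. Therefore

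$$E\|v_\tau\|_2^2\le1\quad\text{at }b=b_2,\text{ for every bounded stopping time }\tau.\tag{2.4}$$

In particular, $\kappa(b_2)\ge2$.

### 2.3. Two lemmas

The first lemma abstracts an argument from [14, 15].

**Lemma 2.2.** *Let $y\ge0$ be continuous and adapted, with $y_0=1$ and $\inf_{t\le1}Ey_t>0$. Suppose that for every bounded stopping time $\sigma$ we have $y_{\sigma+t}\ge y_\sigma y'_t$ for all $t$, where $y'$ is a copy of $y$ independent of the past at $\sigma$. If $p\ge1$ and $\sup_tEy_t^p<\infty$, then $P(\sup_ty_t\ge A)\le A^{-p}$ for all $A>0$.*

*Proof.* Otherwise there are $A>1$ and $K\in\mathbb N$ with $\varrho=P(\max_{t\le K}y_t\ge A)>A^{-p}$. The hitting time $\sigma_n$ of $A^n$ satisfies $P(\sigma_n\le nK)\ge\varrho^n$. So $P(k-1<\sigma_n\le k)\ge\varrho^n/(nK)$ for some integer $k$. By Jensen's inequality, $Ey_k^p\ge c(A^p\varrho)^n/(nK)$, which is unbounded in $n$. □

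The lemma applies to $y_t=\|v_t\|_\infty$: keep only the mass at a maximizing site at time $\sigma$. With (2.2) we get

$$P(\sup_t\|v_t\|_\infty\ge A)\le A^{-\kappa}.\tag{2.5}$$

**Lemma 2.3.** *Let $y\ge0$ be measurable and adapted to a filtration $(\mathcal G_t)$, with $Ey_t$ locally bounded and $E[y_{t+S}\mid\mathcal G_t]\ge2y_t$ for all $t$. Then, for every bounded stopping time $\tau$,*

$$E\int_0^\tau y_t\,dt\le E\int_\tau^{\tau+S}y_t\,dt.$$

*Proof.* We have $2E\int_0^\tau y_tdt\le E\int_0^\tau y_{t+S}dt\le E\int_0^{\tau+S}y_tdt<\infty$. □

If $p>\kappa$, then (2.2) and Lemma 2.1(a) allow us to take $y_t=\|u_t\|_p^p$. Thus

$$E\int_0^\tau\|u_t\|_p^p\,dt\le C\,E\|u_\tau\|_p^p\qquad(p>\kappa),\tag{2.6}$$

where $C=SM_p(S)$ depends neither on $u$ nor on the bounded stopping time $\tau$.

### 2.4. Tail of the total mass

Call $b$ *regular* if $b>b_2$ or the system survives at $b$. Only $b_2$ can fail to be regular. The next proposition adapts [14, 15] to continuous time.

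**Proposition 2.4.** *If $b$ is regular, then $A^{-\kappa}\le P(\tau_A<\infty)\le CA^{-\kappa}$ for $A\ge1$. Moreover:*

(a) *The system survives if and only if $\kappa>1$. In that case $P(Z_\infty>A)\asymp A^{-\kappa}$.*

(b) *For $p>1$, $M_p$ is bounded if and only if $p<\kappa$, and $\chi_p(b)=0$ if and only if $p\le\kappa$.*

*Proof. Step 1.* We claim that for every $\varepsilon>0$ there is a $\delta>0$ such that, for all probability vectors $u$,

$$P(\|u_t\|_1\text{ reaches }2\text{ while }\|u_t\|_\infty\text{ has stayed below }\delta)\le\varepsilon.\tag{2.7}$$

We may assume that $\|u\|_\infty<\delta$.

Suppose that the system survives. The mass $\|u_t\|_1$ is a convex combination of copies of $Z_t$, and $E(\|u_s\|_1-1)^2\le bsM_2(s)\delta$. By Doob's inequality the probability in (2.7) is at most

$$\sup_tE\big|\|u_t\|_1-1\big|\le(bsM_2(s)\delta)^{1/2}+\sup_{t\ge s}E|Z_t-Z_s|.$$

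Choose $s$ large and then $\delta$ small.

Suppose that $b>b_2$, so that $\kappa<2$. Let $\tau$ be the first time at which $\|u_t\|_1=2$ or $\|u_t\|_\infty=\delta$. By (2.6),

$$E(\|u_{\tau\wedge t}\|_1-1)^2\le CE\|u_{\tau\wedge t}\|_2^2\le2C\delta.$$

This proves the claim.

*Step 2.* Put $\pi(A)=P(\tau_A<\infty)$. Apply (2.7) to $v_{\tau_A}/A$ and use (2.5) to get

$$\pi(2A)\le\varepsilon\pi(A)+(\delta A)^{-\kappa}.$$

With $\varepsilon=2^{-\kappa-1}$, iteration gives the upper bound.

The strong Markov property gives $M_p(t)\le A^p+A^p\pi(A)M_p(t)$. For $p>\kappa$ the function $M_p$ is unbounded, so $\pi(A)\ge A^{-p}$. Let $p\downarrow\kappa$.

*Step 3.* If $\kappa>1$, then $\sup_tZ_t$ is integrable and the system survives. Conversely, survival gives $A\pi(A)=E[Z_\infty;\tau_A<\infty]\to0$, so $\kappa>1$. Part (b) follows from Doob's $L^p$-inequality, (2.2) and Lemma 2.1(c).

Finally, fix $p\in(1,\kappa)$. Given $\mathcal F_{\tau_A}$ and $\tau_A<\infty$, the variable $Z_\infty/A$ has mean 1 and $p$th moment at most $\sup_tM_p(t)$. By Hölder's inequality it exceeds $1/2$ with probability at least some $c>0$. This gives the lower tail bound in (a), and the upper one is immediate. □

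## 3. The critical values $b_p$

Section 3.1 shows that $\kappa\ge p_c$ under survival. Section 3.2 gives a finite-time criterion for $b<b_p$, which Section 3.3 applies at $b_2$. Section 3.4 collects the results.

### 3.1. A lower bound for $\kappa$

For walks with polynomial tails, a related bound in terms of the tail exponent of the jumps appears in [15].

**Proposition 3.1.** *If the system survives at $b$, then $\kappa(b)\ge p_c$.*

*Proof.* Let $p>\kappa$. Choose $A$ with $A\pi(A)\le1/2$, and put $\tau=\tau_A$. By (2.6), $f(t)=E[\|v_t\|_p^p;\tau>t]$ is integrable. Since

$$a_t=E[v_t;\tau>t]+E[v_\tau*a_{t-\tau};\tau\le t],$$

we have

$$\|a_t\|_p\le f(t)^{1/p}+A\,E[\|a_{t-\tau}\|_p;\tau\le t].$$

By Minkowski's inequality, the norm of the last term in $L^p([0,T],dt)$ is at most half that of the left-hand side. Hence $\int_0^T\|a_t\|_p^pdt\le2^p\int_0^\infty f$ for all $T$, and so $p\ge p_c$. □

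### 3.2. A finite-time criterion

Fix $p>1$, and put

$$q=p\wedge2,\qquad\vartheta=\min(1/p,1-1/p),\qquad K(T)=\int_T^\infty\|a_t\|_q^q\,dt.$$

Note that $K(T)<\infty$ for $p>p_c$. Write $Z_t^*=\max_{s\le t}Z_s$. For $T>0$, $A>1$ and $n\in\mathbb N$, let

$$\delta=2An^{-\vartheta}+2E\big[(Z_{nT}^*)^p;\,Z_{nT}^*\ge A\big]^{1/p}.$$

**Lemma 3.2.** *If*

$$2^{p-1}\Big(\frac b2p(p-1)M_p(nT)K(T)+\delta^p\Big)<1,\tag{3.1}$$

*then $b<b_p$.*

*Proof. Step 1.* We show that, for some $S\in[T,nT]$ and all $u\in\ell^p$,

$$(E\|u*v_S\|_p^p)^{1/p}\le M_p(nT)^{1/p}\|u*a_T\|_p+\delta\|u\|_p.\tag{3.2}$$

Since $bE\int_0^{\tau_A}\|v_s\|_2^2ds\le A^2$, there is an $S\in\{T,2T,\dots,nT\}$ with

$$bE\int_{S-T}^S1_{\{s<\tau_A\}}\|v_s\|_2^2\,ds\le A^2/n.$$

Put $D=v_S-v_{S-T}*a_T$, so that $\|D\|_1\le2Z_S^*$. On $\{\tau_A>S\}$, (2.1) gives

$$(u*D)(x)=\sqrt b\int_{S-T}^S1_{\{s<\tau_A\}}\sum_yv_s(y)(u*a_{S-s})(x-y)\,dW_y(s).$$

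Consider the operator $u\mapsto1_{\{\tau_A>S\}}u*D$ from $\ell^j$ to $L^j(\Omega\times\mathbb Z^d)$. Its norm is at most $An^{-1/2}$ for $j=2$, by the Itô isometry. It is at most $2A$ for $j=1$ and $j=\infty$, by Young's inequality. By the Riesz–Thorin theorem it is at most $2An^{-\vartheta}$ for $j=p$.

On $\{\tau_A\le S\}$ we use $\|u*D\|_p\le2Z_{nT}^*\|u\|_p$. Now (3.2) follows from $u*v_S=(u*a_T)*v_{S-T}+u*D$.

*Step 2.* For $u\in\ell^1_+$ and any value of $b$,

$$E\|u_t*a_T\|_p^p\le\|u\|_p^p+\frac b2p(p-1)\int_0^t\|a_{t+T-s}\|_q^q\,E\|u_s\|_p^p\,ds.\tag{3.3}$$

To see this, apply Itô's formula to the $p$th power of the martingale $s\mapsto(u_s*a_{t+T-s})(x)$, which is either positive or identically zero. Sum over $x$. With $\mathsf a=a_{t+T-s}$, the drift is $\frac b2p(p-1)$ times

$$\sum_x(u_s*\mathsf a)(x)^{p-2}\sum_yu_s(y)^2\mathsf a(x-y)^2.$$

For $p\le2$ this is at most $\|u_s\|_p^p\|\mathsf a\|_p^p$, because $(u_s*\mathsf a)(x)\ge u_s(y)\mathsf a(x-y)$. For $p\ge2$ it is at most $\|u_s\|_p^p\|\mathsf a\|_2^2$, by the inequalities of Hölder and Young.

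*Step 3.* Drive the systems with parameters $b$ and $b'>b$ by the same noise. Then

$$E\|v_S^{b'}-v_S^b\|_1^p\le E|\mathcal W_{0,S}^{b'}-\mathcal W_{0,S}^b|^p\to0\qquad\text{as }b'\downarrow b.$$

So for some $b'>b$, (3.2) holds for $v_S^{b'}$ with the same constant $M=M_p(nT)$ and a slightly larger $\delta'$, and

$$\varrho=2^{p-1}\Big(\frac{b'}2p(p-1)MK(T)+\delta'^{\,p}\Big)<1.$$

Let $f(t)=E\|u_t\|_p^p$ at the parameter $b'$. The Markov property, Lemma 2.1(a), (3.2) and (3.3) give

$$f(t+S)\le2^{p-1}M\|u\|_p^p+\varrho\sup_{s\le t}f(s).$$

Together with Lemma 2.1(a) on $[0,S]$, this yields $\sup_tf(t)\le C\|u\|_p^p$ with $C$ independent of $u$.

Take $u=1_V$ with $V$ a cube. As $V$ grows, $|V|^{-1}\|1_V*v_t\|_p^p\to Z_t^p$. By Fatou's lemma, $M_p\le C$ at $b'$. □

**Proposition 3.3.** *Let $p>p_c$. Each of the following conditions implies $b<b_p$:*

(i) *$M_p$ is bounded.*

(ii) *$M_{p'}(t)=t^{o(1)}$ as $t\to\infty$, for some $p'$ with $p<p'\le2$.*

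*Proof.* (i) By Doob's inequality, $\sup_tZ_t\in L^p$. Choose $T$, then $A$, then $n$ large to obtain (3.1).

(ii) Pick $p_0\in(p_c,p)$. Since $\|a_t\|_{p_0}^{p_0}$ is nonincreasing and integrable, it is $O(1/t)$. Hence $\|a_t\|_p^p=O(t^{-p/p_0})$, and $K(T)$ decays polynomially. Take $A=T$ and $n=\lceil T^{2/\vartheta}\rceil$. Then $M_p(nT)K(T)\to0$ as $T\to\infty$. Also $\delta\to0$, because

$$E[(Z_{nT}^*)^p;Z_{nT}^*\ge T]\le CT^{p-p'}M_{p'}(nT).\qquad\square$$

For simple random walk in discrete time and $p<2$, a version of (i) was proved in [13] by a chaos expansion.

### 3.3. The point $b_2$

**Proposition 3.4.** *If $p_c<2$ and $\kappa(b_2)=2$, then $b_*>b_2$.*

*Proof.* Let $b=b_2$, $\varepsilon>0$, $A,t\ge1$ and $\tau=\tau_A\wedge t$. By (2.6) and (2.4),

$$E\int_0^\tau\|v_s\|_{2+\varepsilon}^{2+\varepsilon}\,ds\le CA^\varepsilon E\|v_\tau\|_2^2\le CA^\varepsilon.$$

Since $x^2\le x/t+t^\varepsilon x^{2+\varepsilon}$ for $x\ge0$, it follows that

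$$A^2P(\tau_A\le t)\le EZ_\tau^2=1+bE\int_0^\tau\|v_s\|_2^2\,ds\le C(At)^\varepsilon.$$

Integrating over $A$ gives $M_{p'}(t)\le Ct^\varepsilon$ whenever $p'<2-\varepsilon$. So $M_{p'}(t)=t^{o(1)}$ for every $p'<2$. Proposition 3.3(ii) now gives $b_2<b_p\le b_*$ for $p\in(p_c,2)$. □

### 3.4. Proof of Theorems 1.1 and 1.2

*Theorem 1.1(a).* Clearly $b_p$ is nonincreasing. Lemma 2.1(d) then gives continuity, and also positivity, since $b_2>0$. By Lemma 2.1(c), $\chi_p(b)=0$ for $b\le b_p$.

If $b>b_p$, choose $p'<p$ and a regular $b'\in(b_{p'},b)$. Proposition 2.4(b) gives $\kappa(b')\le p'<p$. Hence $\chi_p(b)\ge\chi_p(b')>0$.

*Theorem 1.1(b).* We have $b_p\le b_*$. For $b<b_*$, Propositions 2.4 and 3.1 give $\kappa(b)>1$, $\kappa(b)\ge p_c$, and $b\le b_p$ for $p\le\kappa(b)$. Hence $b_p\to b_*$ as $p\downarrow1$, and

$$\bar p:=\inf\{p>1:b_p<b_*\}\in[p_c,\infty).$$

For $p>p_c$, at $b=b_p$ we have $\chi_p=0$, while $M_p$ is unbounded by Proposition 3.3(i). So Proposition 2.4(b) gives

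$$\kappa(b_p)=p\qquad\text{whenever }p>p_c\text{ and }b_p\text{ is regular}.\tag{3.4}$$

For $p>\bar p$, the value $b_p<b_*$ is regular. Thus $p\mapsto b_p$ is injective on $(\bar p,\infty)$.

*Theorem 1.1(c).* Combine Proposition 2.4 with part (a).

*Theorem 1.2(I).* Every $b$ is regular, so (3.4) gives $\bar p=p_c$. If $p_c>1$, then $b_*=b_{p_c}<\infty$ and $\chi_{p_c}(b_*)=0$. Hence $\kappa(b_*)\ge p_c>1$ and the system survives at $b_*$. The tail exponent is $p_c$ by Theorem 1.1(c). If $p_c=1$, then survival at $b$ gives $b\le b_{\kappa(b)}<b_*$.

*Theorem 1.2(II).* Lemma 2.1(b) gives $b_*=b_2$, so $\bar p\ge2$. If $\bar p=2$, then (3.4) gives $\kappa(b_2)\le\kappa(b_p)=p$ for all $p>2$. By Proposition 3.4 this is impossible when $p_c<2$. □

## 4. Survival versus extinction at $b_2$

Throughout this section $b=b_2$. We show that $\kappa=2$ in the setting of Theorem 1.3, and that $\kappa\ge m$ in the setting of Theorem 1.4.

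### 4.1. Proof of Theorem 1.3

We condition on the noise along a tagged path. This idea is mentioned in [10, Section 1.6.4] and is used in [12]. The argument below needs no regular variation.

**Proposition 4.1.** *If $\int_0^\infty r^2=\infty$, then $\kappa(b_2)=2$.*

*Proof.* Suppose that $\kappa>2$, and fix $p\in(2,\kappa)$.

*Step 1.* For a Brownian motion $B$ independent of $\eta$, put

$$\psi_t(x)=E^\eta\Big[\exp\Big(\sqrt b\int_0^t1_{\{\eta_s=0\}}dB_s+\frac b2L_t\Big);\,\eta_t=x\Big],\qquad y_t=\psi_t(0).$$

Then $Ey_t=r(t)$ and

$$d\psi_t=\mathcal L\psi_t\,dt+\delta_0\,y_t\,(\sqrt b\,dB_t+b\,dt).\tag{4.1}$$

We have $N_p(t)=E^\xi E[\mathcal W_{0,t}(\xi)v_t(\xi_t)^{p-1}]$. By Girsanov's theorem,

$$N_p(t)=E^\xi E[F^{p-1}],\qquad F=E^{\xi'}[\mathcal W_{0,t}(\xi')e^{bL_t};\,\xi'_t=\xi_t].$$

Take $B_s=\int_0^sdW_{\xi_z}(z)$, which is a Brownian motion independent of $\xi$. Integrating out first the noise off the path $\xi$, and then $\xi$, gives $E[F\mid B]=y_t$. By Jensen's inequality, $Ey_t^{p-1}\le N_p(t)\le1$.

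Lemma 2.2 applies to $y$, by restricting to paths that are at $0$ at time $\sigma$. Since $p-1>1$, the variable $y^*=\sup_ty_t$ is integrable. If $\tau$ is the hitting time of $A$ by $y$, then, as $A\to\infty$,

$$P(\tau<\infty)=o(1/A),\qquad E(y^*\wedge A)^2=o(A).\tag{4.2}$$

*Step 2.* Duhamel's formula gives $y_t=r(t)+\sqrt b\int_0^tr(t-s)y_s\,dB_s$. So $f(t)=Ey_t^2$ solves $f=r^2+b\,r^2\star f$. By (2.3) and the hypothesis, $f(S)\ge2$ for some $S$. Hence Lemma 2.3 applies to $y^2$.

For $x\ne0$, (4.1) gives

$$\psi_t(x)=\int_0^t2e^{-2(t-s)}(\psi_s*\widehat a)(x)\,ds\le(1-e^{-2t})\sup_{s\le t}\|\psi_s\|_\infty.$$

Therefore $\|\psi_t\|_\infty\le\max_{s\le t}y_s$. Moreover, $\sum_xP_x(\,\cdot\,;\eta_s=0)$ is a probability measure. So for a bounded stopping time $\sigma$, Jensen's inequality bounds the conditional expectation of $y_{\sigma+s}^2$ by $e^{3bs}\|\psi_\sigma\|_\infty^2$. Apply Lemma 2.3 to $\tau\wedge T$ and let $T\to\infty$ to get

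$$E\int_0^\tau y_t^2\,dt\le Se^{3bS}E(y^*\wedge A)^2=o(A).\tag{4.3}$$

*Step 3.* Put $Y_t=\sum_x\psi_t(x)h(x)$. Since $\mathcal Lh=-b\delta_0$, (4.1) gives $dY_t=\sqrt b\,y_t\,dB_t$. By (4.3), $E[Y_\tau^2;\tau<\infty]=o(A)$. By (4.2) and the Cauchy–Schwarz inequality, we can fix $A$ such that $E[Y_\tau;\tau<\infty]\le1/2$.

Let $H$ be the hitting time of $0$ by $\eta$, and extend $r$ by zero to $[-\infty,0)$. The Markov property gives

$$r(t)=E[y_t;\tau>t]+E\Big[\sum_x\psi_\tau(x)\,E_x\,r(t-\tau-H);\,\tau<\infty\Big].$$

By Minkowski's inequality,

$$\|r\|_{L^2[0,T]}\le\Big(E\int_0^\tau y_t^2\,dt\Big)^{1/2}+\frac12\|r\|_{L^2[0,T]}.$$

Hence $r\in L^2$, a contradiction. □

Now suppose that $g(t)=O(t^{-3/2})$, so that $p_c\le5/3$. Write a tilde for the Laplace transform. As $z\downarrow0$,

$$1-b\tilde g(z)=b\int_0^\infty(1-e^{-zt})g(t)\,dt\le C\sqrt z.$$

Hence $\tilde r(z)=\tilde g(z)/(1-b\tilde g(z))\ge cz^{-1/2}$. On the other hand, since $r\le1$, for every $t_0$ we have

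$$\tilde r(z)\le t_0+(2z)^{-1/2}\|r\|_{L^2[t_0,\infty)}.$$

So $r\notin L^2$. Propositions 4.1 and 3.4 give $b_*>b_2$. The kernel is therefore of type I, and Theorem 1.2 completes the proof. □

### 4.2. Proof of Theorem 1.4

The split into diagonal and off-diagonal terms used below is familiar from point interactions in two dimensions [9, 11].

*Step 1.* For a pair $I=\{i,j\}\subset\{1,\dots,m\}$, let $1_I$ be the indicator of $\{x_i=x_j\}$ in $(\mathbb Z^d)^m$. Let $\mathcal A$ be the generator of $m$ independent walks, and put $\mathcal H=\mathcal A+b_2\sum_I1_I$. This is a bounded self-adjoint operator on $\ell^2$, and $E\prod_iU_{0,t}(x_i,y_i)$ is the kernel of $e^{t\mathcal H}$.

It suffices to prove that $\mathcal H\le0$. Indeed, testing $e^{t\mathcal H}$ against $\sum_{x\in V}\delta_{(x,\dots,x)}$ then gives

$$\sum_{x,y\in V}E\,v_t(y-x)^m\le|V|.$$

Letting the cube $V$ grow, we get $N_m\le1$, so $\kappa(b_2)\ge m$. By monotonicity and Proposition 2.4(b), $\chi_m(b')=0$ for all $b'<b_2$. Hence $b_m=b_2$, and Theorem 1.2 shows that the kernel is of type II.

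*Step 2.* The inequality $\mathcal H\le0$ is unchanged by a rescaling of time, so we may take the symbol to be exactly $\lambda$. Integrals over tori are normalized. Then $1/b_2=\int(2\lambda)^{-1}$, and $-\mathcal A$ has symbol $\Lambda(k)=\sum_{l=1}^m\lambda(k_l)$.

For $f\in\ell^2$ put $f_I=1_If$. The Cauchy–Schwarz inequality gives

$$\Big(\sum_I\|f_I\|_2^2\Big)^2=\Big|\Big\langle f,\sum_If_I\Big\rangle\Big|^2\le\langle f,-\mathcal Af\rangle\int\frac{|\sum_I\hat f_I|^2}{\Lambda}.$$

It is therefore enough to bound the last integral by $b_2^{-1}\sum_I\|f_I\|_2^2$.

Both $\hat f_I$ and

$$R_I(k)=\lambda(k_i+k_j)+\sum_{l\notin I}\lambda(k_l)$$

depend only on $k_i+k_j$ and $(k_l)_{l\notin I}$. Moreover,

$$\Big|\sum_I\hat f_I\Big|^2\le\sum_I|\hat f_I|^2\sum_J(R_I/R_J)^{1/2}.$$

By symmetry, take $I=\{1,2\}$. Fix $k_1+k_2,k_3,\dots,k_m$, and hence $R=R_I$, which lies in $(0,2m]$ almost everywhere. It remains to show that

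$$\int\frac{dk_1}\Lambda+\sum_{J\ne I}\int\Big(\frac R{R_J}\Big)^{1/2}\frac{dk_1}\Lambda\le\frac1{b_2}.\tag{4.4}$$

*Step 3.* Assume that $\alpha\le1/4$. The constants below do not depend on $\alpha$ or $m$. By (1.4), the measure $\mu(s)$ of $\{\lambda\le s\}$ is at most $Cs^{1+\alpha}$ for all $s>0$, and at least $cs^{1+\alpha}$ for $s\le1$.

The square root of the symbol of a symmetric walk is subadditive. So $\lambda(k_1+k_2)\le2\lambda(k_1)+2\lambda(k_2)$, which gives $\Lambda\ge R/2$. We also have $1/\Lambda\le1/(4\lambda(k_1))+1/(4\lambda(k_2))$. Hence

$$\int\frac{dk_1}\Lambda\le2\int\min\Big(\frac1{4\lambda},\frac2R\Big)=\frac1{b_2}-\frac12\int_0^{R/8}\frac{\mu(s)}{s^2}\,ds\le\frac1{b_2}-\frac c\alpha\Big(\frac R{8m}\Big)^\alpha.$$

If $J\ne I$, then some $i\in\{1,2\}$ is not in $J$. For this $i$ we have $R_J\ge\lambda(k_i)$ and $\Lambda\ge\max(R/2,\lambda(k_i))$. Splitting according to $2^{l-1}R<\lambda(k_i)\le2^lR$, we bound the term $J$ in (4.4) by

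$$CR^\alpha\sum_{l\in\mathbb Z}\frac{2^{l(1/2+\alpha)}}{\max(1,2^l)}\le C'R^\alpha.$$

There are fewer than $m^2$ such terms, and $(8m)^{-\alpha}\ge1/2$ for $\alpha\le m^{-2}$. Thus (4.4) holds for $\alpha\le c_0/m^2$, with $c_0$ small. □

## 5. Behavior near $b_*$

Section 5.1 shows that averaging over the noise lowers the critical moment exponent by a definite amount, which forces $b_{**}<b_*$. Section 5.2 proves exponential extinction.

### 5.1. Proof of Theorem 1.5

Let $\varphi_t=E^{\xi'}[e^{bL_t};\,\xi'_t=\xi_t]$, which is a function of $\xi$.

**Lemma 5.1.** *If $b<b_{**}$, $\theta>0$ and $E\varphi_t^\theta>1$ for some $t$, then $1+\theta\ge p_c$.*

*Proof.* We have $\varphi_{s+t}\ge\varphi_s\varphi'_t$, where $\varphi'$ is computed from the increments of $\xi$ after time $s$. So Lemma 2.3 applies to $\varphi^\theta$, for some $S$, in the filtration of $\xi$.

Let $\tau$ be the hitting time of $A$ by the continuous nondecreasing process $E^{\xi'}e^{bL_t}$. Since $b<b_{**}$, we can choose $A>1$ with $P(\tau<\infty)<1$. As $\varphi_t\le Ae^{bS}$ for $t\le\tau+S$, the lemma gives $E\int_0^\tau\varphi_t^\theta\,dt<\infty$.

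Put $p=1+\theta$. We have $\varphi_t\ge a_t(\xi_t)$. By Hölder's inequality, for $s\le t$ and any $z$,

$$\sum_xa_{t-s}(x)a_t(z+x)^\theta\le\|a_{t-s}\|_p\|a_t\|_p^\theta\le\|a_{t-s}\|_p^p.$$

Hence

$$\|a_t\|_p^p=E\,a_t(\xi_t)^\theta\le E[\varphi_t^\theta;\tau>t]+E[\|a_{t-\tau}\|_p^p;\tau\le t].$$

Integrate over $[0,T]$ and absorb the last term, using $P(\tau<\infty)<1$. This gives $\int_0^\infty\|a_t\|_p^p\,dt<\infty$. □

**Lemma 5.2.** *Let $\theta\in(0,1)$, $p=1+\theta$ and $\theta'=\theta-(1-\theta)\theta^2/p^2$. If $N_p(t)>1$, then $E\varphi_t^{\theta'}\ge N_p(t)$.*

*Proof. Step 1.* Define two laws of $(\xi,W)$ by

$$\widetilde P=\mathcal W_{0,t}(\xi)\,P^\xi\otimes P,\qquad\mathbb Q=\frac{F^\theta}{N_p(t)}\widetilde P,\qquad\text{where }F=v_t(\xi_t).$$

Under $\widetilde P$ the path $\xi$ has law $P^\xi$, and $\widetilde E[F\mid\xi]=\varphi_t$. Given $\xi$, the processes

$$W_y^\xi(s)=W_y(s)-\sqrt b\int_0^s1_{\{\xi_z=y\}}dz$$

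are independent Brownian motions under $\widetilde P$.

Put $\ell=E_{\mathbb Q}\log F$. It is finite, since $x^p|\log x|\le C(x+x^{p+1})$. Nonnegativity of the relative entropy of $\mathbb Q$ with respect to $\widetilde P$ gives

$$\theta\ell\ge\log N_p(t)>0.\tag{5.1}$$

*Step 2.* For $x$ with $a_t(x)>0$, let $\Gamma_s^x=E[v_t(x)^p\mid\mathcal F_s]$. Under $\mathbb Q(\cdot\mid\xi_t=x)$ the noise has density $\Gamma_t^x/\Gamma_0^x$. The Clark–Ocone formula [19] gives $d\Gamma_s^x=p\sqrt b\,\Gamma_s^x\sum_yw_s^x(y)\,dW_y(s)$, where

$$w_s^x(y)=\frac{E[v_t(x)^{p-1}v_s(y)U_{s,t}(y,x)\mid\mathcal F_s]}{\Gamma_s^x}=\mathbb Q(\xi_s=y\mid\xi_t=x,\mathcal F_s).\tag{5.2}$$

Write $w=w^{\xi_t}$, and put

$$G=\sqrt b\int_0^t\sum_yw_s(y)\,dW_y(s),\qquad\Sigma=b\int_0^t\|w_s\|_2^2\,ds\le bt,\qquad J=E_{\mathbb Q}\Sigma.$$

By Girsanov's theorem, $E_{\mathbb Q}G=pJ$. Also $\log(F^p/\Gamma_0^{\xi_t})=pG-p^2\Sigma/2$ and $\Gamma_0^x\le N_p(t)$. With (5.1) we get

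$$\tfrac12p^2J\ge p\ell-\log N_p(t)\ge\ell.\tag{5.3}$$

*Step 3.* Let

$$G^\xi=\sqrt b\int_0^t\sum_yw_s(y)\,dW_y^\xi(s)=G-b\int_0^tw_s(\xi_s)\,ds.$$

By (5.2), $E_{\mathbb Q}G^\xi=pJ-J=\theta J$. The variable $\mathcal E=\exp(\theta G^\xi-\theta^2\Sigma/2)$ satisfies $\widetilde E[\mathcal E\mid\xi]=1$. By (5.3),

$$E_{\mathbb Q}\log\mathcal E=\theta^2J/2\ge\theta^2\ell/p^2.$$

Apply Hölder's inequality given $\xi$, and then Jensen's inequality under $\mathbb Q$:

$$E\varphi_t^{\theta'}\ge\widetilde E[F^{\theta'}\mathcal E^{1-\theta'}]=N_p(t)\,E_{\mathbb Q}[F^{\theta'-\theta}\mathcal E^{1-\theta'}]\ge N_p(t)\exp\Big(\Big[\theta'-\theta+(1-\theta')\frac{\theta^2}{p^2}\Big]\ell\Big).$$

The bracket is nonnegative by the choice of $\theta'$. □

We now prove Theorem 1.5. If $b_2=b_*$, then $b_{**}=b_*$ by (1.1).

Suppose that $b_2<b_*$. By Theorem 1.2 we have $p_c\in(1,2)$, $b_*<\infty$ and $\kappa(b_*)=p_c$. Choose $p\in(p_c,2)$ so close to $p_c$ that the exponent of Lemma 5.2 satisfies $0<\theta'<p_c-1$. At $b_*$ we have $N_p(t)>1$ for some $t$, and hence $E\varphi_t^{\theta'}>1$. By bounded convergence this inequality persists at some $b<b_*$. Lemma 5.1 then gives $b_{**}\le b<b_*$. □

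### 5.2. Proof of Theorem 1.6

We verify the fractional moment criterion of [8], as is done in [14, 16], but we use (2.6) in place of a change of measure.

We may assume that $\zeta\le1$ in (1.3), so that $E|\xi_t|^\zeta\le Ct$. Fix $\gamma\in(0,1)$ with $\zeta(1-\gamma)/\gamma>d$. Hölder's inequality with the weight $(1+|x|)^\zeta$ gives

$$\sum_xa_t(x)^{1-\gamma}\le Ct,\qquad t\ge1.\tag{5.4}$$

By Jensen's inequality, $\|a_t\|_p^p\ge(Ct)^{-(p-1)/\gamma}$. So $p_c\ge1+\gamma$, as claimed in Section 1.4.

Let $b>b_*$. Then $b$ is regular and $\kappa=1$. Fix a small $\varepsilon\in(0,\gamma)$, and put $p=1+\varepsilon$ and $\theta=1-\varepsilon$. For large $T$ put $A=T^{2/\gamma}$.

By (2.6), $E\int_0^{\tau_A}\|v_t\|_p^p\,dt\le CA^\varepsilon$. So there is a $t\in[T,2T]$ with

$$E[\|v_t\|_p^p;\tau_A>t]\le CT^{2\varepsilon/\gamma-1}.$$

Write $\theta=\beta(1-\gamma)+(1-\beta)p$, where $\beta=2\varepsilon/(\gamma+\varepsilon)$. Hölder's inequality and (5.4) give

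$$\sum_xE[v_t(x)^\theta;\tau_A>t]\le(CT)^\beta\big(CT^{2\varepsilon/\gamma-1}\big)^{1-\beta},$$

$$\sum_xE[v_t(x)^\theta;\tau_A\le t]\le P(\tau_A\le t)^\varepsilon\sum_xa_t(x)^\theta\le A^{-\varepsilon}(CT)^{\varepsilon/\gamma}.$$

For $\varepsilon$ small, both bounds tend to $0$ as $T\to\infty$. Thus $\varrho=\sum_xE\,v_t(x)^\theta<1$ for some $t$.

The Markov property and the subadditivity of $x\mapsto x^\theta$ give $EZ_{nt}^\theta\le\varrho^n$. Since $s\mapsto EZ_s^\theta$ is nonincreasing, the theorem follows. □
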